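\documentclass[11pt]{article}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{alphabetictheorem}{Theorem}
\renewcommand{\thealphabetictheorem}{\Alph{alphabetictheorem}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\Fl}{\mathfrak F}
\newcommand{\Nl}{\mathfrak N}
\newcommand{\m}{\mathfrak m}
\newcommand{\ii}{\sqrt{-1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

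\title{Symplectic and smooth classification of\\ non-degenerate singularities of integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify non-degenerate singular fibers of integrable Hamiltonian systems, subject to the usual non-splitting condition, up to fiberwise symplectomorphisms. The dimension, the rank, the Williamson type and the number of critical orbits are arbitrary. We construct an explicit normal form and a complete system of independent invariants, which are Taylor series along the walls of the bifurcation diagram. We also find all smooth moduli of such singularities, and determine exactly when Zung's almost direct product decomposition can be made smooth.
\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to solve the semilocal symplectic classification problem for non-degenerate singularities of integrable systems with any number of degrees of freedom.

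An integrable system on a symplectic manifold $(M^{2n},\omega)$ is a map $F\colon M\to\R^n$ whose components Poisson commute and are independent almost everywhere. Its \emph{fibers} are the connected components of the level sets of $F$. A \emph{singularity} is the germ of this fibration along a compact fiber $L$, and equivalences of singularities are required to take fibers to fibers. All objects are of class $C^\infty$. We call a singularity \emph{non-degenerate} if all points of $L$ are non-degenerate and the non-splitting condition holds (Definition~\ref{def:ns}).

The topology of such singularities is described by a theorem of Zung \cite{Z}. Each of them is homeomorphic to an \emph{almost direct product}, that is, to the quotient of a product of regular, elliptic, hyperbolic and focus-focus factors by a free componentwise action of a finite group. The combinatorics of these quotients is studied in \cite{BF,O,I,KoO}.

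The symplectic classification has been known mainly for the individual factors. Elliptic singularities have no invariants \cite{E}. Hyperbolic singularities with one degree of freedom were classified by Dufour, Molino and Toulet \cite{DMT}. Focus-focus singularities were classified by V\~u Ng\d{o}c \cite{V} for one pinch point, and by Pelayo and Tang \cite{PT} for several. In higher dimension, Casta\~no-Bernard \cite{CB} treated the simplest focus singularity of rank one, and Wacheux \cite{W} found the asymptotics of actions near semitoric singularities. Dullin and V\~u Ng\d{o}c \cite{DV} constructed Taylor series invariants of saddle-saddle fibers. Invariants of structurally stable singularities, a subclass studied in the real-analytic category in \cite{KO}, are discussed by Kudryavtseva \cite{Ku}. To our knowledge, no complete $C^\infty$ classification has been published even for saddle-saddle fibers; see \cite[Section 2]{BMMT} for the surrounding problems.

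The smooth classification lies between these two. Bolsinov and Izosimov \cite{BI} described the smooth moduli of focus-focus singularities in dimension four. They used them to disprove Zung's conjecture that the almost direct product decomposition is always smooth. This leaves open what the smooth moduli are in general, and for which singularities the conjecture does hold.

To state our results, we encode each hyperbolic or focus factor by a graph $K_j$ whose vertices are its critical points. The product $K=K_1\times\dots\times K_k$ is the \emph{skeleton}. The space of fibers $B$ of the direct product has a \emph{wall} $\Sigma_j$ over which the $j$-th factor is singular. Our first result says that Zung's decomposition becomes symplectic once every factor is allowed to depend on the first integrals of the others.

\begin{alphabetictheorem}[=Proposition \ref{prop:model} + Theorem \ref{thm:quot}]
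Every non-degenerate singularity is fiberwise symplectomorphic to the quotient of an explicit model $M(\phi,S)$ by a finite group. The model is a fiber product over $B$, built from a function $\phi_{j,v}$ on $B$ for each vertex $v$ of each $K_j$, and a function $S_{j,e}$ on $B$ for each edge $e$. Apart from a normalization, these functions can be prescribed arbitrarily.
\end{alphabetictheorem}

Theorem~\ref{thm:main} tells when two models are symplectomorphic. From it we extract independent invariants. Let $\J_j$ be the space of Taylor series along $\Sigma_j$, whose coefficients are smooth functions on the wall, and let $\J_j^0$ consist of the series that vanish at the origin. Let $\Lambda$ be the lattice of smooth action variables. A \emph{marking} consists of discrete choices, such as a basis of $\Lambda$ and a labeling of the skeleton.

\begin{alphabetictheorem}[=Theorems \ref{thm:free} and \ref{thm:quot}]\label{thmB}
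Marked singularities with skeleton $K$, up to symplectomorphism, are in one-to-one correspondence with collections consisting, for each $j$, of
\begin{enumerate}
\item a series in $\J_j$ for every vertex of $K_j$, vanishing on $\Sigma_j$ and with positive linear coefficient, the mean of these series being fixed;
\item an element of $H^1(K_j;\J_j^0)/H^1(K_j;2\pi\Lambda)$.
\end{enumerate}
Thus there are as many free series as there are edges in the graphs $K_j$. An arbitrary non-degenerate singularity is determined by these invariants of a finite covering, by the action of the deck group on $K$, and by one more invariant which takes finitely many values.
\end{alphabetictheorem}

For a single factor this gives the theorems of \cite{DMT,V,PT}. The general case is not just their version with parameters. The invariants of one factor are functions on the base of the others, and coordinates on that base are fixed only through the singular action variables, which involve the first factor again. We resolve this by induction on the strata of $B$. It turns out that with more than one factor, Taylor series at the singular value do not suffice (Remark~\ref{rem:taylor}).

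The normal form also settles the smooth problem. The \emph{combinatorial type} of a singularity is the discrete part of its normal form.

\begin{alphabetictheorem}[=Theorem \ref{thm:smooth}]
The only smooth moduli of singularities of a given combinatorial type are the ideals $(\phi_{j,v})\subset C^\infty(B,\C)$ attached to the focus factors, considered up to equivariant diffeomorphisms of $B$.
\end{alphabetictheorem}

\begin{alphabetictheorem}[=Theorem \ref{thm:zung} + Corollary \ref{cor:zung}]
A non-degenerate singularity is diffeomorphic to an almost direct product if and only if, for every focus factor, the family of these ideals is trivial along the wall. For $n>2$, Zung's conjecture holds for all singularities of a given combinatorial type if and only if every nearby fiber of focus type and corank two contains just one critical orbit.
\end{alphabetictheorem}

In particular, the conjecture is true when there are no focus components. On the other hand, it can fail for a fiber with a single point of rank zero, and the obstruction can be infinitely flat (Example~\ref{ex}).

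\section{Basic definitions and facts on non-degenerate singularities}

\subsection{The linear model and its base}

Fix integers $r,k_e,k\ge0$. Each index $j\in[k]:=\{1,\dots,k\}$ is declared either \emph{hyperbolic} or \emph{focus}. The \emph{linear model} is
$$E=E_0\times E_1\times\dots\times E_k .$$
Here $E_0=\mathbb T^r\times\R^r\times\C^{k_e}$ has coordinates $(\vartheta,t,z)$, the standard symplectic form $\omega_0$, and the toric moment map $q_0=(t,|z_1|^2/2,\dots)$ with image $B_0=\R^r\times\R^{k_e}_{\ge0}$. The space $E_j$ is $\R^2$ for hyperbolic $j$ and $\C^2$ for focus $j$. It has coordinates $u_j,w_j$, the form $\Re(dw_j\wedge du_j)$ and the function $q_j=u_jw_j$. Put $L_0=q^{-1}(0)$, and let $T_E$ be the torus generated by $q_0$ and the functions $\Im q_j$.

The \emph{half-axes} of $E_j$ are the components of $\{q_j=0\}\setminus\{0\}$. Those with $u_j\neq0$ are \emph{outgoing}, and the others are \emph{incoming}. A \emph{branch} is a choice of one half-axis in each $E_j$, or equivalently an open orbit in $L_0$. We write $\exp G$ for the time one flow of a Hamiltonian $G$. If $G=G(q)$, it multiplies $u_j$ by $e^{\partial_jG}$ and $w_j$ by $e^{-\partial_jG}$, where $\partial_j=\partial/\partial q_j$ in the hyperbolic case and $\partial_j=2\,\partial/\partial q_j$ in the focus case.

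A \emph{bouquet} is a finite union of \emph{rays}, each a copy of $[0,\infty)$ or $(-\infty,0]$, glued at $0$, with both signs present. A \emph{base} is the germ at the origin of
$$B=B_0\times B_1\times\dots\times B_k,$$
where $B_j$ is a bouquet for hyperbolic $j$, and $B_j=\C$ for focus $j$. In the latter case $\C$ counts as the only ray. The natural coordinates are $x_0,\dots,x_k$. We write $x_j=H_j+\ii J_j$ for $j\geq1$, with $J_j=0$ in the hyperbolic case.

A choice of one ray in each $B_j$ gives a \emph{chamber}. A choice of two rays of opposite signs in each bouquet gives a \emph{sheet}. Functions, vector fields and maps are \emph{smooth} if they are smooth on every sheet. Thus a smooth function is smooth on each chamber, and its Taylor series along the \emph{wall} $\Sigma_j=\{x_j=0\}$ is the same for all rays of $B_j$. Let $\m(B)$ be the space of smooth functions vanishing at the origin. For $A\subset[k]$ put
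$$\Sigma_A=\bigcap_{j\in A}\Sigma_j,\qquad \Fl_A=\{f\in C^\infty(B)\mid f\text{ is flat along }\Sigma_A\},\qquad \Nl_A=\bigcap_{i\notin A}\Fl_i,$$
where $\Fl_i=\Fl_{\{i\}}$, and let $\J_j=C^\infty(B)/\Fl_j$.

We use Borel's lemma with parameters. A Taylor series along $\Sigma_A$, with smooth coefficients defined on a common neighborhood of the origin, is the series of a smooth function. If the coefficients are flat along $\Sigma_i$, or vanish over a ray of $B_i$, for some $i\notin A$, then the usual construction gives a function with the same property. We also use that $\Fl_j$ is stable under multiplication by functions whose derivatives grow at most like powers of $|x_j|^{-1}$.

\begin{lemma}[cf. \cite{MV}]\label{lem:int}
The first integrals of $E$ near $\mathbb T^r\times0$ are the smooth functions on the base in which every bouquet has four rays, one for each quadrant of $E_j$. Near other orbits of $L_0$ the same holds, with $B_j=\R$ for the hyperbolic components that are not at the origin.
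\end{lemma}
\begin{proof}
Restricting a first integral to transversals to the branches gives a smooth function on each sheet. For the elliptic components we use Whitney's theorem on even functions. Conversely, a smooth function on the base gives a function on $E$ which is smooth on every closed orthant of the hyperbolic coordinates, and on the union of any two adjacent orthants. Hence it is smooth.
\end{proof}

\subsection{Normal charts}

We rely on the following form of Eliasson's theorem, due to Miranda and Zung \cite[Theorem 2.1]{MZ}.

\begin{theorem}\label{thm:MZ}
Let $O$ be a compact non-degenerate orbit of the $\R^n$-action. Then there are a linear model $E$ and a finite symplectic covering $\Phi$ of a neighborhood of $O$ by a neighborhood of $\mathbb T^r\times0$ in $E$, which takes the fibration of $q$ to that of $F$. Its deck group consists of elements of $T_E$ composed with sign changes $(u_j,w_j)\mapsto(-u_j,-w_j)$ of hyperbolic components.
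\end{theorem}

\begin{remark}
It is noted in \cite{KO} that it is unclear whether the literature contains a complete proof of the underlying local normal form for all Williamson types. We use this normal form as a published result. A reader who shares that concern may include it in the definition of non-degeneracy.
\end{remark}

By non-degeneracy, $F\circ\Phi$ is a locally invertible function of $q$ on every sheet. Using the flows, we extend $\Phi$ to a germ of a local symplectomorphism along the whole of $L_0$. This is unambiguous because the set of times that move a point into a polydisc is convex. A compact non-degenerate fiber $L$ consists of finitely many orbits, and the boundary of an orbit consists of orbits of smaller dimension \cite[Section 3]{Z}. So $L$ is covered by the images of $L_0$ under these maps.

\begin{definition}[cf. {\cite[Definition 9.7]{BF}}, \cite{Z}]\label{def:ns}
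The fiber $L\subset F^{-1}(0)$ satisfies the \emph{non-splitting condition} if all its compact orbits have the same linear model and the same standard bifurcation diagram. That is, there are local coordinates on $\R^n$, one real or complex coordinate for each component of the model, with the following property. Near every compact orbit, after renumbering components of the same type, the coordinate attached to a singular component vanishes wherever the quadratic function of that component does.
\end{definition}

By \cite[Section 6]{Z}, a torus $T$ with $\dim T=\dim T_E$ acts effectively near $L$, and is generated by first integrals. Let $\Lambda$ be the lattice of its generators that have period $2\pi$ and vanish on $L$. Periodic first integrals of $E$ are combinations of $q_0$ and $\Im q_j$. So $\Phi$ induces a finite covering $T_E\to T$, and after dividing $E$ by its kernel we may assume $T_E=T$.

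The circle that rotates a given elliptic or focus component does not depend on the compact orbit. Indeed, its generator is, up to sign, the only primitive element of $\Lambda$ conormal to the corresponding coordinate subspace. Choose a complement $\mathbb T^r\subset T$ to the product of these circles, and use it as the regular torus in every model. We now replace $F$ by a moment map $x=(x_0,\dots,x_k)$ with the same fibers:
\begin{itemize}
\item $x_0$ is the moment map of $\mathbb T^r$ and the elliptic circles;
\item for hyperbolic $j$, $x_j=H_j$ is the coordinate from Definition~\ref{def:ns};
\item for focus $j$, $x_j=H_j+\ii J_j$, where $J_j$ generates the $j$-th circle, and $H_j$ is a real component of the $j$-th coordinate that is independent of $J_j$.
\end{itemize}
Applying the symplectic maps $(u,w)\mapsto(w,-u)$ and $(u,w)\mapsto(\bar u,\bar w)$ if necessary, we can make $\Phi$ a normal chart in the following sense.

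\begin{definition}
A \emph{normal chart} is a map $\Phi$ as above for which $x_0=q_0$, $J_j=\Im q_j$, $H_j$ vanishes on $\{q_j=0\}$, and $\partial H_j/\partial\Re q_j>0$.
\end{definition}

Let $Z_j$ be the set where $dx_j=0$. In a normal chart it is $\{u_j=w_j=0\}$. The next lemma is well known for one hyperbolic or focus component \cite{DMT,V,PT}.

\begin{lemma}\label{lem:jets}
\begin{enumerate}
\item If $q_j$ and $q_j'$ come from two normal charts near a point $P\in L\cap Z_j$, then $q_j'-q_j$ is flat along $\Sigma_j$.
\item Given a normal chart and real first integrals $f_j$, flat along $\Sigma_j$, there is a normal chart at the same orbit in which the quadratic functions are $q_j+f_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $\mathcal I$ be the ideal of $Z_j$, and let $X$ be the Hamiltonian field of $\Re q_j'$. Monomials in $u_j',w_j'$ and their conjugates are eigenfunctions of $X$ with integer eigenvalues, and the other coordinates of the second chart are invariant. Hence $\prod_{|m|<N}(X-m)$ maps every function into $\mathcal I^N$. In the first chart $Xu_j=au_j$, where $a=\partial_j\Re q_j'$ is a first integral. Therefore
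$$u_j\prod_{|m|<N}(a-m)\in\mathcal I^N\quad\text{for all }N.$$
The number $a(P)$ is an eigenvalue of $X$ on $\mathcal I/\mathcal I^2$ with positive real part, so $a(P)=1$. The factors with $m\ne1$ are thus invertible, and $a-1$ is flat along $Z_j$. This means that $\partial_j\Re(q_j'-q_j)$ is flat along $\Sigma_j$. It remains to note that $q_j'-q_j$ is real and vanishes on $\Sigma_j$.

2. The path $q+sf$ of diffeomorphisms of the base is generated by a field $\sum f_j^s\,\partial/\partial\Re q_j$ with $f_j^s\in\Fl_j$. The Hamiltonian $-\sum f^s_j\log|u_j|$ is smooth, $T$-invariant and flat along $L_0$, and its field projects to this one. Its flow gives the required change of chart.
\end{proof}

\subsection{Skeletons and product coverings}

In this section we recover the combinatorial part of Zung's theorem in the form we need. We use the permutation language of Oshemkov \cite{O}.

Put $W_j=\langle\tau_j,\mu_j\mid\tau_j^2=1\rangle$ for hyperbolic $j$. For focus $j$ put $W_j=\langle\mu_j\rangle\cong\Z$ and $\tau_j=1$. Let $\E_j$ be a finite set with a transitive right action of $W_j$, in which $\tau_j$ has no fixed points if $j$ is hyperbolic. It defines an oriented graph $K_j$. The edges are the elements of $\E_j$, the vertices are the orbits of $\tau_j$, and the edge $e$ goes from $o(e):=\{e,e\tau_j\}$ to $o(e\mu_j)$.

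For focus $j$ the graph is a cycle, which we call its only \emph{face}. For hyperbolic $j$ it is the singular fiber of a Morse function on a surface. Its positive and negative faces are the orbits of $\mu_j$ and of $\mu_j\tau_j$. Each vertex has four corners, and each edge lies on one face of each sign.

We call $K=\prod K_j$ a \emph{skeleton}. Its base $B$ has one ray of $B_j$ for each face of $K_j$. Each cell $\sigma=\prod\sigma_j$ of $K$ has a local base $B_\sigma$ with a natural map to $B$. The rays of its $j$-th bouquet are the four corners of $\sigma_j$ if $\sigma_j$ is a vertex, and the two sides of $\sigma_j$ if it is an edge.

Now let $L$ be a non-degenerate singularity, and let $\E$ be the set of its open orbits. The Hamiltonian field $X_j$ of $H_j$ acts on $L_0$ by $(u_j,w_j)\mapsto(e^{as}u_j,e^{-as}w_j)$ with $\Re a>0$, and does not move the other components.

Every trajectory of $X_j$ in $L$ converges at both ends to points of $Z_j$. To see this, suppose first that it lies in all $Z_i$ with $i\ne j$, but not in $Z_j$. Its orbit is then a torus times a line. The ends of this orbit accumulate only on compact orbits, where convergence is clear from the normal form. Any other trajectory outside $Z_j$ can be moved arbitrarily close to one of this kind by the flows of the $X_i$, which commute with $X_j$. It then arrives at the same compact orbits along half-axes of the same kind, and so it converges too.

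For $\mathbf e\in\E$, follow $X_j$ backwards. We arrive at $Z_j$ along an outgoing half-axis. Replacing it by the opposite half-axis gives an open orbit $\mathbf e\tau_j$. Replacing it by the incoming half-axis adjacent to it through $\{x_j>0\}$, or by the only incoming one in the focus case, gives an open orbit $\mathbf e\mu_j^{-1}$. The inverse $\mu_j$ is obtained by following $X_j$ forwards.

Following all the $X_j$ backwards, we see that $\mathbf e$ is the image of the branch $\{u_j>0\text{ or }u_j\neq0\text{ for all }j\}$ of some normal chart. The branches of this chart lie in the orbits
\begin{equation}\label{eq:branches}
\mathbf e\,g_1\cdots g_k,\qquad g_j\in\{1,\tau_j,\mu_j^{-1},\tau_j\mu_j^{-1}\},
\end{equation}
in whatever order the factors $g_j$ are applied. So the actions of different $W_j$ commute, and $W=\prod W_j$ acts on $\E$. This action is transitive because $L$ is connected.

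\begin{definition}
A singularity is of \emph{product type}, with skeleton $K$, if $\E\cong\prod\E_j$ as a $W$-set, with $\E_j$ as above. A \emph{marking} consists of this identification, the numbering of the components, the functions $x_0$ and $J_j$, and the coorientations of the walls given by the $H_j$.
\end{definition}

\begin{proposition}\label{prop:cover}
Let $G_j$ be finite quotients of $W_j$, with $\tau_j\neq1$ in $G_j$ for hyperbolic $j$, such that the action on $\E$ factors through $G=\prod G_j$. Then the singularity has a regular covering of product type with $\E_j=G_j$. Its deck group $\Gamma$ is the stabilizer in $G$ of an open orbit $\mathbf e_0$.
\end{proposition}
\begin{proof}
For $P\in L$, consider the local branches of $L$ at $P$. A \emph{labeling} at $P$ assigns to each of them an element $g\in G$, such that the branch lies in $\mathbf e_0g$, and the labels of different branches are related as in \eqref{eq:branches}. A labeling is determined by the label of one branch, which can be chosen in $|\Gamma|$ ways. It restricts to labelings at nearby points. So labeled points form a covering of $L$, and $\Gamma$ acts simply transitively on its fibers by left multiplication. This covering extends to a neighborhood of $L$. Its open orbits are indexed by $G$, with $W$ acting on the right. The torus action and the normal charts lift, since the covering is trivial over open orbits.
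\end{proof}

Such groups $G_j$ always exist: take the image of $W_j$ in the permutation group of $\E$, times $\Z_2$ if necessary.

For a singularity of product type, the orbits $O_\sigma\subset L$ correspond to the cells $\sigma$ of $K$, and the compact orbits correspond to vertices. The outgoing branches at a vertex lie in different orbits, so a normal chart has no deck transformations. It is therefore an embedding near the compact orbit. It is also injective on each orbit of $L_0$, since two points of an orbit can be moved simultaneously close to $\mathbb T^r\times 0$. The map $x$ lifts to a map $M\to B$, which sends a quadrant to the ray of its face. By Lemma~\ref{lem:int}, first integrals near $O_\sigma$ are smooth functions on $B_\sigma$. Since the graphs $K_j$ and their faces are connected, global first integrals are smooth functions on $B$.

\section{Symplectic structures on non-degenerate singularities}

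Until Section~\ref{sec:quot}, $M$ is a marked singularity of product type. Hamiltonians are normalized to vanish on $L$.

\subsection{Normal functions and transit functions}

\begin{definition}
A system of \emph{normal functions} consists of a smooth function $\phi_{j,v}=H_{j,v}+\ii J_j$ on $B$ for each $j$ and each vertex $v$ of $K_j$, such that $H_{j,v}$ is real, vanishes on $\Sigma_j$, and $\partial H_{j,v}/\partial H_j(0)>0$. A \emph{normal atlas} consists of a system of normal functions and of normal charts $\Phi_v$, one for each vertex $v=(v_1,\dots,v_k)$ of $K$, in which $q_j=\phi_{j,v_j}$.
\end{definition}

\begin{proposition}\label{prop:atlas}
Normal atlases exist. Their normal functions $\phi_{j,v}$ are unique modulo $\Fl_j$, and every choice of real flat terms is possible.
\end{proposition}
\begin{proof}
Take any normal charts. By the first part of Lemma~\ref{lem:jets}, the Taylor series of $q_j$ along $\Sigma_j$ agree for two vertices joined by an edge in a direction $i\neq j$. So, for fixed $v_j$, they define a single series on $B$. By Borel's lemma it is the series of a normal function $\phi_{j,v_j}$. Now apply the second part of Lemma~\ref{lem:jets}.
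\end{proof}

For a branch $\beta$ at a vertex $v$, consider the Lagrangian submanifold of $E$ where $\vartheta=0$, $z$ is real, and the coordinate along each chosen half-axis is $\pm1$ (just $1$ in the focus case). Let $Y_{v,\beta}$ be its image under $\Phi_v$. We parametrize it by $z$, $t$ and $x_1,\dots,x_k$. For $k_e=0$ it is a section over a sheet, and we call it a \emph{section} in general. Put
$$\ell(q)=q\log|q|-q\quad(q\in\R),\qquad \ell(q)=\Re(q\log q-q)\quad(q\in\C).$$
Suppose that two branches differ only in the $j$-th half-axis, which is outgoing for $\beta$ and incoming for $\beta'$. Then, over their common chambers,
\begin{equation}\label{eq:corner}
Y_{v,\beta}=\exp\bigl(-\ell(\phi_{j,v_j})\bigr)\circ Y_{v,\beta'},
\end{equation}
because $\exp(-\ell(q_j))$ divides $u_j$ by $|q_j|$ in the real case, and by $q_j$ in the complex case.

\begin{lemma}\label{lem:sec}
\begin{enumerate}
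\item If sections $Y,Y'$ of two normal charts pass through the same open orbit, then $Y'=\exp(G)\circ Y$ for a smooth function $G$ on the sheet.
\item If $G$ is smooth on a chamber and $\exp(G)\circ Y=Y$ over it, then $G\in2\pi\Lambda$.
\item Smooth functions on the sheets of $B_\sigma$, which agree modulo $2\pi\Lambda$ on common chambers, define an element of $\m(B_\sigma)/2\pi\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Write $Y'$ in the chart of $Y$. It is equivariant under the rotations $z_i\mapsto-z_i$, which belong to $T$. By Whitney's theorem on even functions, the angles $\vartheta$, the phases of the $z_i$ and the logarithms of the coordinates along the half-axes are smooth functions of $x$. They are the components of a $1$-form whose Hamiltonian flow takes $Y$ to $Y'$. This form is closed since both sections are Lagrangian.

2. The map $\exp G$ fixes the whole orbit of each point of $Y$, including its points near the compact orbit. Since $dG$ is bounded, the trajectories of these points stay where the chart is an embedding. So $dG$ is a period of $E$ at each regular point of the chamber, and $G\in2\pi\Lambda$ by continuity.

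3. An element of $\Lambda$ is determined by its differential at the origin. Choose representatives which all have the same differential there.
\end{proof}

Let $\epsilon$ be an edge of $K$ in direction $j$, going from $v$ to $v'$. A choice of half-axes in the other components gives a branch $\beta$ at $v$ and a branch $\beta'$ at $v'$, in the same open orbit. Define the \emph{transit function} $S_\epsilon$ by
\begin{equation}\label{eq:transit}
Y_{v',\beta'}=\exp(S_\epsilon)\circ Y_{v,\beta}.
\end{equation}
For $i\neq j$, relation \eqref{eq:corner} involves the same function $\phi_{i,v_i}$ at both ends of $\epsilon$. So, by Lemma~\ref{lem:sec}, the different choices of half-axes define a single element $S_\epsilon\in\m(B_\epsilon)/2\pi\Lambda$.

Consider the complex of cellular cochains which assign to a cell $\sigma$ an element of $\m(B_\sigma)$, with the usual differential $\delta$. Choose representatives of the $S_\epsilon$. By Lemma~\ref{lem:sec}, $\delta S$ takes values in $2\pi\Lambda$. Taking differentials at the origin, we see that $\delta S$ is a coboundary with coefficients in $\Lambda\otimes\R$. Since $H^2(K;\Z)$ has no torsion, it is a coboundary with coefficients in $2\pi\Lambda$. Hence we may, and always do, choose the representatives so that $\delta S=0$.

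\begin{proposition}\label{prop:change}
\begin{enumerate}
\item If one normal atlas gives $(\phi,S)$, then the other normal atlases give exactly the pairs $(\phi',S')$ with $\phi'_{j,v}-\phi_{j,v}\in\Fl_j$ and
$$S'_\epsilon=S_\epsilon+\Delta_{j,v_j}+G_{v'}-G_v\mod 2\pi\Lambda,\qquad \Delta_{j,v_j}:=\ell(\phi'_{j,v_j})-\ell(\phi_{j,v_j})\in\Fl_j,$$
where the $G_v\in\m(B_v)$ are arbitrary.
\item Two marked singularities having atlases with the same $\phi$ and $S$ are symplectomorphic over the identity map of $B$.
\end{enumerate}
\end{proposition}
\begin{proof}
1. Write $Y'_{v,\beta}=\exp(R_{v,\beta})\circ Y_{v,\beta}$. By \eqref{eq:corner} for both atlases and Lemma~\ref{lem:sec}, the functions $R_{v,\beta}+\sum_i\Delta_{i,v_i}$, where the sum is over the outgoing half-axes of $\beta$, define an element $G_v\in\m(B_v)/2\pi\Lambda$. Substitute this into \eqref{eq:transit}. The terms with $i\ne j$ cancel, and we get the formula. Every $G_v$ occurs, because we can compose $\Phi'_v$ with the flow of a first integral.

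2. The map $\Phi_v'\circ\Phi_v^{-1}$ is a symplectic germ along each orbit $O_\sigma$ with corner $v$, and it commutes with the flows. We claim that the germs coming from the two ends of an edge $\epsilon$ coincide.

Let $D\subset E$ be the slice where $u_j=\pm1$ on the half-axis of $\epsilon$, and let $D'$ be the similar slice $w_j=\pm1$ at the other end. Let $\iota\colon D\to D'$ preserve the point of the base and all the other components. Then
$$\Phi_{v'}\circ\iota=\exp(S_\epsilon)\circ\Phi_v\quad\text{on }D.$$
Indeed, this holds on the sections by \eqref{eq:transit}. Both sides commute with the flows of $x_0$ and of $\phi_{i,v_i}$ for $i\neq j$, and these flows spread the sections over a dense subset of $D$. The flows of $\phi_{j,v_j}$ spread $D$ over a neighborhood of a point of $O_\epsilon$. So the transition between the two charts near this point is determined by $\phi$ and $S$, which proves the claim.

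By equivariance, the germs then coincide along all adjacent orbits. Thus all corners of a cell give the same germ. We obtain a local symplectomorphism along $L$ which is bijective on $L$, and hence is a symplectomorphism of germs.
\end{proof}

\subsection{Splitting of the transit cocycle}

A transit function depends on an edge of $K$ and is defined only on a local base. In this section we show that one global function for each edge of each $K_j$ is enough.

Given functions $S_{j,e}\in\m(B)$, where $e$ is an edge of $K_j$, put $S_\epsilon=S_{j,e}$ for every edge $\epsilon$ of $K$ that projects onto $e$. This is a cocycle, and we call it \emph{split}. For a cycle $\zeta$ in $K_j$, let $S_j(\zeta)$ be the corresponding sum of the $S_{j,e}$.

\begin{lemma}\label{lem:split}
Every $1$-cocycle is cohomologous to a split one. A split cocycle is a coboundary if and only if, for every $j$,
\begin{enumerate}
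\item[(a)] $S_j(\zeta)\in\Fl_j$ for every cycle $\zeta$ in $K_j$;
\item[(b)] $S_j(c)$ vanishes over the ray $c$, for every face $c$ of $K_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A\subset[k]$, and choose a face $c_i$ for each $i\notin A$. This singles out a stratum $\Sigma_{A,c}\subset\Sigma_A$ and a complex
$$K_{A,c}=\prod_{j\in A}K_j\times\prod_{i\notin A}c_i,$$
in which $c_i$ is regarded as an abstract polygon. A cell of $K_{A,c}$ is the same as a cell $\sigma$ of $K$ together with a stratum of $B_\sigma$ lying over $\Sigma_{A,c}$. Hence the Taylor series of a cocycle $S$ along these strata form an ordinary cocycle on $K_{A,c}$. Its coefficients lie in the vector space of series along $\Sigma_{A,c}$. Its periods depend only on the cohomology class of $S$. Taking $A=\{j\}$ and $A=\varnothing$, we see that (a) and (b) are necessary. Conversely, (a) and (b) imply that the periods vanish for all $A$ and $c$.

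We now make $S$ flat along $\Sigma_A$, treating the sets $A$ in order of decreasing size. When we come to $A$, the cocycle is already flat along $\Sigma_{A\cup\{i\}}$ for all $i\notin A$. So the cocycle on $K_{A,c}$ takes values in the series that are flat at the walls $\Sigma_i$, $i\notin A$. By the K\"unneth formula, it is the sum of a coboundary and of cocycles pulled back from the factors of $K_{A,c}$, all with values in such series.

By Borel's lemma, extend these series to functions in $\Nl_A$ supported over the rays $c_i$. For the $0$-cochain, use instead the corresponding corner in $B_v$. A polygon $c_i$ passes through each edge of $K_i$ at most once, so a cochain on $c_i$ is also a cochain on $K_i$. We thus obtain a coboundary plus a split cocycle. Subtracting them, for all $c$, makes $S$ flat along $\Sigma_A$. The sets $A'$ treated earlier are not affected, since $\Nl_A\subset\Fl_{A'}$ whenever $A'\not\subset A$.

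After the step $A=\varnothing$ the cocycle is zero, which proves the first statement. If all periods vanish, only coboundaries are needed at each step, which proves the second.
\end{proof}

\begin{definition}
A \emph{datum} $\D=(\phi,S)$ consists of a system of normal functions and a split cocycle. Its \emph{actions} are the functions $I_j$ on $B$ given, over the ray $c$ of $B_j$, by
\begin{equation}\label{eq:action}
I_j=\sum_{e\in c}\bigl(S_{j,e}-\ell(\phi_{j,o(e)})\bigr).
\end{equation}
For focus $j$ we consider $I_j$ on the set $J_j\neq0$, and use the principal branch of the logarithm.
\end{definition}

By Proposition~\ref{prop:change} and Lemma~\ref{lem:split}, every marked singularity has an atlas that gives a datum. By \eqref{eq:corner} and \eqref{eq:transit}, $\exp I_j$ is the identity. So the $I_j/2\pi$ are the singular action variables.

\subsection{Every datum is realized}\label{sec:model}

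Given a datum $\D=(\phi,S)$, we construct a singularity $M(\D)$. For each vertex $v$ of $K$ take the block $\{|u_j|,|w_j|<2\}\subset E$, near $L_0$. Map it to $B_v$ by solving $x_0=q_0$, $\phi_{j,v_j}=u_jw_j$ for the point $b$ of the base.

For each edge of $K$ in direction $j$, glue the zone $\frac12<|u_j|<2$ along its outgoing half-axis to the zone $\frac12<|w'_j|<2$ along its incoming half-axis by
$$w_j'=\pm1/u_j .$$
The point $b$ and the coordinates in all other components are kept. The sign is dictated by the half-axes, and is $+$ in the focus case. The result is a smooth manifold $M(\phi)$. It is the fiber product over $B$ of a toric factor and of $k$ families of curves, each obtained by the usual plumbing of the nodes of a real or complex curve with graph $K_j$. In particular, the fibers of $M(\phi)\to B$ are compact and connected.

Along an edge $e$ of $K_j$, going from $v$ to $v'$, we have the coordinate $\rho=\log|u_j|=-\log|w_j'|$, which takes all real values on $L$. In the focus case we also have $\theta=\arg u_j$. Fix $R>0$ and a smooth non-decreasing function $a(\rho)$, with $a=0$ for $\rho\le-R$, $a(-\rho)=1-a(\rho)$ and $a'\le1/R$. Put
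$$h_j(b,\rho)=(1-a(\rho))H_{j,v}(b)+a(\rho)H_{j,v'}(b)+a'(\rho)S_{j,e}(b).$$
Define a $2$-form $\omega_j$ as $dh_j\wedge d\rho-dJ_j\wedge d\theta$ along the edges, and as $\Re(dw_j\wedge du_j)$ near the vertices. The two expressions agree for $|\rho|\geq R$. Let $M(\D)$ be $M(\phi)$ with the closed form
$$\omega=\omega_0+\omega_1+\dots+\omega_k .$$

\begin{proposition}\label{prop:model}
For large $R$, $M(\D)$ is a non-degenerate singularity of product type with datum $\D$.
\end{proposition}
\begin{proof}
Take a point of $L$, and let $A$ be the set of those $j$ for which it lies outside the necks $|\rho|\le R$. The matrix $\partial h_j/\partial H_i$, $i,j\notin A$, at $b=0$ is a positive diagonal matrix, bounded below independently of $R$, plus $O(1/R)$. So for large $R$ the functions $h_j$ can replace the $H_j$, $j\notin A$, as coordinates, and then $\omega$ is in Darboux form. Along a fiber, $h_j$ depends only on its own $\rho$, so the fibers are Lagrangian. The blocks give a normal atlas near the compact orbits, and the flows carry non-degeneracy to all of $L$.

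It remains to compute the transit functions. Let $Y^R$ be the sections on which the coordinates along the half-axes have modulus $e^{-R}$. Then $Y_{v,\beta}=\exp(R\sum_i\pm H_{i,v_i})\circ Y^R_{v,\beta}$, with $+$ for outgoing half-axes and $-$ for incoming ones. Along an edge, $\partial/\partial\rho$ is the Hamiltonian vector of $h_j(\cdot,\rho)$ with $\rho$ frozen. So the passage from $Y^R_{v,\beta}$ to $Y^R_{v',\beta'}$ is the flow of
$$\int_{-R}^Rh_j\,d\rho=R(H_{j,v_j}+H_{j,v_j'})+S_{j,e}.$$
Hence $S_\epsilon=S_{j,e}$.
\end{proof}

\subsection{The main classification theorem}

Let $\mathcal G$ be the group of diffeomorphisms of $B$ that preserve $x_0$, all $J_j$, each chamber, and each wall with its coorientation. It acts on data by pullback. This action corresponds to changing the functions $H_j$, which are not part of the marking.

\begin{definition}\label{def:equiv}
We write $\D\sim\D'$ if for every $j$, after adding suitable elements of $2\pi\Lambda$ to the $S'_{j,e}$,
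\begin{enumerate}
\item[(i)] $\phi'_{j,v}-\phi_{j,v}\in\Fl_j$ for all vertices $v$ of $K_j$;
\item[(ii)] $S'_j(\zeta)-S_j(\zeta)\in\Fl_j$ for all cycles $\zeta$ in $K_j$;
\item[(iii)] $I'_j=I_j$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item Every marked singularity of product type is symplectomorphic to some $M(\D)$.
\item A diffeomorphism $\psi$ of $B$ is induced by a marked symplectomorphism $M(\D)\to M(\D')$ if and only if $\psi\in\mathcal G$ and $\psi^*\D'\sim\D$.
\end{enumerate}
\end{theorem}
\begin{proof}
The first statement follows from Propositions~\ref{prop:change} and \ref{prop:model}. In the second, the condition $\psi\in\mathcal G$ is clearly necessary, and after changing coordinates on the base we may assume $\psi=\mathrm{id}$. A symplectomorphism over the identity takes normal atlases to normal atlases. So, by Proposition~\ref{prop:change}, it exists if and only if (i) holds and the split cocycle
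$$S'_{j,e}-S_{j,e}-\Delta_{j,o(e)}$$
is a coboundary plus a cocycle with values in $2\pi\Lambda$. By the K\"unneth formula, the latter can be taken split, and we absorb it into $S'$. Since $\Delta_{j,v}\in\Fl_j$, condition (a) of Lemma~\ref{lem:split} becomes (ii). By \eqref{eq:action}, condition (b) becomes (iii).
\end{proof}

\subsection{Description of independent invariants}

In this section we eliminate the group $\mathcal G$ from Theorem~\ref{thm:main}. For each $A\subset[k]$, choose a linear complement $V_A$ to $\Nl_A\cap\Fl_A$ in $\Nl_A$. We require $V_{[k]}$ to contain all polynomials in $x$.

\begin{lemma}\label{lem:dec}
We have $C^\infty(B)=\bigoplus_AV_A$. Moreover, $\Fl_A=\bigoplus_{A'\not\supset A}V_{A'}$ and $\Nl_A=\bigoplus_{A'\subset A}V_{A'}$.
\end{lemma}
\begin{proof}
If $f$ is flat along $\Sigma_{A'}$ for all $A'\supsetneq A$, then by Borel's lemma its series along $\Sigma_A$ is the series of a unique element of $V_A$. Subtracting these elements in order of decreasing $|A|$, we get $f=\sum f_A$. Next, $V_{A'}\subset\Fl_A$ whenever $A'\not\supset A$. So if $A'$ is maximal with $f_{A'}\neq0$, then $f$ is not flat along $\Sigma_{A'}$. This shows that the sum is direct, and gives the formula for $\Fl_A$. The formula for $\Nl_A$ follows.
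\end{proof}

In particular, $U_j:=\bigoplus_{A\ni j}V_A$ maps isomorphically onto $\J_j$. We call a datum \emph{reduced} if, for each $j$, all $H_{j,v}$ and $S_{j,e}$ belong to $U_j$, and the mean of the $H_{j,v}$ over $v$ is $H_j$.

\begin{theorem}\label{thm:free}
Every marked singularity of product type is symplectomorphic to $M(\D)$ with $\D$ reduced. If $\D,\D'$ are reduced, $\psi\in\mathcal G$ and $\psi^*\D'\sim\D$, then $\psi=\mathrm{id}$. Consequently, a complete system of independent invariants is formed by the series $H_{j,v}\in\J_j$ of a reduced datum, together with the classes
$$[S_j]\in H^1(K_j;\J_j^0)/H^1(K_j;2\pi\Lambda).$$
\end{theorem}
\begin{proof}
We first note a property of the actions. For any datum, \eqref{eq:action} gives
$$\frac{\partial I_j}{\partial H_i}=\sum_{e\in c}\Bigl(\frac{\partial S_{j,e}}{\partial H_i}-\frac{\partial H_{j,o(e)}}{\partial H_i}\log|\phi_{j,o(e)}|\Bigr).$$
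This expression is single-valued. It is bounded for $i\neq j$, since $\partial H_{j,v}/\partial H_i$ vanishes on $\Sigma_j$. For $i=j$ it tends to $+\infty$ at the origin. So near the origin every matrix
$$Q_A=(\partial I_j/\partial H_i)_{i,j\notin A}$$
has positive definite symmetric part and bounded inverse. The derivatives of the inverse grow at most like powers of $\prod_{j\notin A}|x_j|^{-1}$.

\emph{Existence.} Take the mean of the $H_{j,v}$ as the new coordinate $H_j$. We remove the $V_A$-components of $H_{j,v}$ and $S_{j,e}$ for all $j\notin A$, treating the sets $A$ in order of decreasing size.

Let $\D^0$ be obtained from the current datum $\D^1$ by deleting these components. Let $\D^s$ be the linear path between them, with actions $I_j^s$. Then $\partial_sI_j^s\in\Nl_A$ for $j\notin A$. Solve the linear system
$$\sum_{i\notin A}\frac{\partial I^s_j}{\partial H_i}\,f^s_i=-\partial_sI_j^s,\qquad j\notin A.$$
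By the estimates on $Q_A^{-1}$, the solution lies in $\Nl_A$. The flow of $\sum_{i\notin A}f_i^s\,\partial/\partial H_i$ gives $\psi\in\mathcal G$ with $\psi^*I_j^1=I_j^0$ for $j\notin A$. Moreover, $\psi^*f-f\in\Nl_A$ for every smooth $f$.

Take as the new datum the $j$-th part of $\D^0$ for $j\notin A$, and the $j$-th part of $\psi^*\D^1$ for $j\in A$. It is equivalent to $\psi^*\D^1$ in the sense of Definition~\ref{def:equiv}, so it describes the same singularity. It differs from $\D^1$ by elements of $\Nl_A$. By Lemma~\ref{lem:dec}, the components removed earlier do not reappear. The mean of the $H_{j,v}$ remains equal to $H_j$ modulo $\Fl_j$. After the last step all functions lie in $U_j$. Since $H_j\in U_j$ and $U_j\cap\Fl_j=0$, the mean is then exactly $H_j$.

\emph{Uniqueness.} Since $\Lambda\subset U_j$, we may assume that (i)--(iii) hold for $\psi^*\D'$ and $\D$ without adding elements of $2\pi\Lambda$. Averaging (i) over $v$ gives $\psi^*x_j-x_j\in\Fl_j$. We show by downward induction on $A$ that $\psi$ agrees with the identity to infinite order along $\Sigma_A$.

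Let $j\notin A$. By (i), (ii) and the induction hypothesis, the functions $H'_{j,v}-H_{j,v}$ and $S'_j(\zeta)-S_j(\zeta)$ are flat along $\Sigma_{A\cup\{j\}}$. They belong to $U_j$, so by Lemma~\ref{lem:dec} they are flat along $\Sigma_A$. Therefore $I_j'-I_j$ is flat along $\Sigma_A$, away from $\Sigma_j$. By (iii), so is $\psi^*I_j'-I_j'$. Thus $\psi$ preserves, to infinite order along $\Sigma_A$, the functions
$$x_0,\qquad J_1,\dots,J_k,\qquad H_i\ \ (i\in A),\qquad I_j'\ \ (j\notin A).$$
On each chamber, away from the walls $\Sigma_j$ and from the sets $J_j=0$ with $j\notin A$ focus, these functions form a coordinate system. Indeed, $Q_A$ has positive definite symmetric part, and $(H_j)_{j\notin A}$ ranges over a convex set, so the map is an injective local diffeomorphism. This completes the induction step. For $A=\varnothing$ we get $\psi=\mathrm{id}$.

Finally, $U_j\cong\J_j$. So two reduced data are equivalent exactly when the listed invariants coincide, and all admissible values of the invariants occur.
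\end{proof}

The bijection just constructed depends on the choice of the spaces $V_A$. The criterion of Theorem~\ref{thm:main} involves no such choice.

\begin{remark}\label{rem:taylor}
If $k\geq1$ and the wall $\Sigma_j$ has positive dimension, then $\J_j$ contains an infinite-dimensional space of series whose coefficients are flat at the origin. A singularity has only countably many markings. Hence there is a continuum of pairwise non-symplectomorphic singularities whose data have the same Taylor series at the origin. This applies, for instance, to every saddle-saddle singularity of product type.
\end{remark}

\subsection{Singularities which are not of product type}\label{sec:quot}

A \emph{symmetry} of a marked singularity is a fiberwise symplectomorphism which preserves the marking, except that it may act on the $W_j$-sets $\E_j$ by automorphisms. The deck transformations in Proposition~\ref{prop:cover} are symmetries, and they preserve $x$. If a group of automorphisms of the $\E_j$ preserves a datum $\D$, it acts on $M(\D)$ by permuting the blocks and changing signs of the pairs $(u_j,w_j)$. We call this action \emph{standard}.

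\begin{theorem}\label{thm:quot}
\begin{enumerate}
\item Let a finite group $\Gamma$ act on a marked singularity by symmetries preserving $x$. Every other action by symmetries which induces the same action on $K$ is conjugate, by a marked automorphism, to the product of the given one and a homomorphism $\chi\colon\Gamma\to T$. This homomorphism is unique.
\item Every non-degenerate singularity is symplectomorphic to a quotient $M(\D)/\Gamma$, where $\Gamma$ is finite, $\D$ is $\Gamma$-invariant, and the action is the standard one multiplied by some $\chi\colon\Gamma\to T$. Conversely, every such quotient by a free action is a non-degenerate singularity.
\end{enumerate}
\end{theorem}
\begin{proof}
1. By Theorem~\ref{thm:free}, a marked automorphism acts trivially on $B$. So it takes a normal atlas to one with the same $\phi$ and $S$. By the proof of Proposition~\ref{prop:change}, it moves the sections by functions $G_v$ with $\delta G\in2\pi\Lambda$. Choosing representatives with the same differential at the origin, we see that it equals $\exp G$ for a unique $G\in\m(B)/2\pi\Lambda$.

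Two actions therefore differ by a $1$-cocycle of $\Gamma$ with values in $\m(B)/2\pi\Lambda$. This group contains $T=(\Lambda\otimes\R)/2\pi\Lambda$, on which $\Gamma$ acts trivially, and the quotient is a real vector space. By averaging, the cocycle is cohomologous to one with values in $T$, that is, to a homomorphism. Coboundaries have zero differential at the origin, so this homomorphism is unique.

2. Take a covering from Proposition~\ref{prop:cover}, with datum $(\phi,S)$, and let $N=|\Gamma|$. The series of the $\phi_{j,v}$ along the walls are canonical, so by averaging we can make $\phi$ invariant. For $\gamma\in\Gamma$, the pair $(\phi,\gamma S)$ is also a datum of the covering. Hence $\gamma S-S$ is cohomologous to a split cocycle with values in $2\pi\Lambda$. If $\bar S$ is the average of $S$, then $N(S-\bar S)$ is cohomologous to such a cocycle $\lambda$.

The kernel of $W_j\to G_j$ is $\pi_1(K_j)$. Replace $G_j$ by the quotient of $W_j$ by the kernel of $\pi_1(K_j)\to H_1(K_j;\Z/N)$. On the new covering all periods of $\lambda$ are divisible by $N$. So $S-\bar S$ becomes cohomologous to a cocycle with values in $2\pi\Lambda$. Thus the pullback of $(\phi,\bar S)$ is a datum of the new covering, invariant under the new deck group. It remains to apply Theorem~\ref{thm:main} and part 1. The converse is clear.
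\end{proof}

A symplectomorphism carries a marked covering of product type to another one. Hence two non-degenerate singularities are symplectomorphic if and only if they have such coverings with the same action of the deck group on $K$, the same invariants of Theorem~\ref{thm:free}, and trivial relative homomorphism $\chi$. The group $\mathrm{Hom}(\Gamma,T)$ is finite, so this proves Theorem~\ref{thmB}.

\section{Smooth structures on non-degenerate singularities}

From now on we write a singularity as $M(\D)/\Gamma$, as in Theorem~\ref{thm:quot}. Its \emph{combinatorial type} consists of $r$, $k_e$, the skeleton with the action of $\Gamma$, and $\chi$. The smooth fibration $M(\phi)$ and the action of $\Gamma$ on it do not depend on $S$. For focus $j$, let $(\phi_{j,v})$ be the ideal generated by $\phi_{j,v}$ in $C^\infty(B,\C)$.

\begin{lemma}\label{lem:lift}
Let $j$ be a focus index. In a normal chart, let $u',w'$ be complex functions which cut out $Z_j$ transversally. Suppose that $u'w'$ is a first integral which cuts out $\Sigma_j$ transversally. Then $u'w'$ is equal to $gq_j$ or to $g\bar q_j$, where $g$ is a non-vanishing first integral.
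\end{lemma}
\begin{proof}
Fix all components other than $E_j$. Then $(u',w')$ is a local diffeomorphism of $\C^2$, and $u'w'=f(u_jw_j)$ for a local diffeomorphism $f$ of $\C$. Bolsinov and Izosimov \cite[Theorem 3.3]{BI} proved that such an $f(z)$ is divisible by $z$ if it preserves orientation, and by $\bar z$ otherwise. So the Taylor series of $u'w'$ along $\Sigma_j$ is divisible by $q_j$, or by $\bar q_j$. The claim follows from Borel's lemma and the divisibility of flat functions.
\end{proof}

\begin{theorem}\label{thm:smooth}
Let $M(\D)/\Gamma$ and $M(\D')/\Gamma$ have the same combinatorial type.
\begin{enumerate}
\item Let $\psi$ be a $\Gamma$-equivariant diffeomorphism of $B$ which preserves each chamber, each facet of $B_0$, and each wall with its coorientation. Then $\psi$ lifts to a $\Gamma$-equivariant diffeomorphism $M(\D)\to M(\D')$ inducing the identity on $K$ if and only if
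$$\psi^*(\phi'_{j,v})=(\phi_{j,v})\quad\text{for all focus }j\text{ and all vertices }v\text{ of }K_j.$$
\item The two singularities are always homeomorphic.
\end{enumerate}
\end{theorem}
\begin{proof}
1. Necessity follows from Lemma~\ref{lem:lift}. Conversely, the condition gives $\psi^*\phi'_{j,v}=g_{j,v}\phi_{j,v}$ with $g_{j,v}(0)\neq0$. For hyperbolic $j$ this holds automatically, with $g_{j,v}>0$. Likewise, $\psi$ multiplies the $i$-th elliptic component of $x_0$ by a positive function $g_i$. The value $g_{j,v}(0)$ is constant on the $\Gamma$-orbit of $v$, so we can choose the logarithms of the $g_{j,v}$ equivariantly.

Take a smooth function $\kappa$ on $\R$ which is $0$ near $-\infty$, is $\frac12$ on $[-1,\infty)$, and has small derivative. Put $\nu_j=\frac12+\kappa(\log|w_j|)-\kappa(\log|u_j|)$. In the block of a vertex $v$, define
\begin{equation}\label{eq:rescale}
b\mapsto\psi(b),\quad\vartheta\mapsto\vartheta,\quad z_i\mapsto\sqrt{g_i}\,z_i,\quad(u_j,w_j)\mapsto\bigl(g_{j,v_j}^{\nu_j}u_j,\;g_{j,v_j}^{1-\nu_j}w_j\bigr).
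\end{equation}
Near $L$, we have $\nu_j=0$ in the outgoing gluing zones and $\nu_j=1$ in the incoming ones. So these maps agree on overlaps, and define an equivariant smooth map covering $\psi$. Since $\kappa'$ is small, it restricts to a diffeomorphism of each half-axis. Its differential at the points of $L$ is block triangular with invertible blocks. Hence it is a diffeomorphism of germs.

2. Use \eqref{eq:rescale} with $\psi=\mathrm{id}$. For focus $j$, the ratio $g=\phi'_{j,v}/\phi_{j,v}$ is now defined only off $\Sigma_j$. It is bounded away from $0$ and $\infty$, and is never negative real, because the two functions have the same imaginary part and the same coorientation. Use the principal branch of $\log g$. Let $\nu_j$ be a slowly varying function of $\log|w_j/u_j|$, equal to $0$ near $-\infty$ and to $1$ near $+\infty$, and let the map be the identity on $\{u_jw_j=0\}$. We obtain an equivariant continuous map which is bijective on every fiber, hence a homeomorphism.
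\end{proof}

For $n=2$ and one focus factor, the first part is the description of smooth structures by gluing maps given in \cite{BI}. The second part recovers Zung's decomposition theorem, since $M(\D)$ is a direct product for $\phi_{j,v}=x_j$ and $S=0$.

\section{All obstructions to smooth almost direct product decomposition}

For a focus index $j$, write $B=\C\times\Sigma_j$. The ideals $(\phi_{j,v})$, $v\in K_j$, can be viewed as a family of tuples of ideals on $\C$, parametrized by $\Sigma_j$. We call this family \emph{trivial} if there are a smooth map $y\colon B\to\C$, cutting out $\Sigma_j$ transversally, and germs $p_v\colon\C\to\C$, such that
\begin{equation}\label{eq:triv}
(\phi_{j,v})=(p_v\circ y)\quad\text{for all }v.
\end{equation}

\begin{theorem}\label{thm:zung}
For a non-degenerate singularity $M(\D)/\Gamma$ the following are equivalent:
\begin{enumerate}
\item it is diffeomorphic to an almost direct product;
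\item one of its finite coverings is diffeomorphic to a direct product;
\item the family of ideals is trivial for every focus index $j$.
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly 1 implies 2. Assume 2. Apply Proposition~\ref{prop:cover} to a common finite covering of this direct product and $M(\D)$. We get a singularity $M^*$ of product type which covers both. Each focus wall of its base $B^*$ is cut out by the moment map $y$ of one focus factor of the direct product. Each component of $Z_j$ projects to one critical point of that factor. Near this point there are coordinates $u',w'$ with $u'w'=p(y)$. By Lemma~\ref{lem:lift}, condition \eqref{eq:triv} holds on $B^*$, after replacing $p$ by $\bar p$ if necessary.

The covering $M^*\to M(\D)$ commutes with $W$, so it induces a product of maps $B_i^*\to B_i$. Choosing a preimage of each ray gives a smooth section $B\to B^*$. Pulling back $y$ by this section, we get \eqref{eq:triv} on $B$. So 2 implies 3.

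Assume 3. We first show that $y$ can be chosen $\Gamma$-invariant, by a standard argument with Euler-like vector fields (cf. \cite{BLM}). Write a point of $B$ as $(x,b)\in\C\times\Sigma_j$, and let $\xi_0$ be the Euler field of $\Sigma_j$. In the coordinates $(y,b)$, the Euler field in $b$ preserves all the ideals. In the coordinates $(x,b)$ it has the form $\xi=\xi_0+\eta(x,b)$, where $\eta$ is tangent to $\C$ and $\eta(x,0)=0$. The group $\Gamma$ preserves $x$ and $\xi_0$ and permutes the ideals. So after averaging we may assume that $\eta$ is invariant, while still $\xi\phi_{j,v}=g_v\phi_{j,v}$. Here $g_v(x,0)=0$, because $\xi$ vanishes for $b=0$. Solve
$$\frac{dX}{ds}=\frac1s\,\eta(X,sb),\qquad X(1)=x,$$
and define the new $y$ by $y(x,b)=X(0)$. The right-hand side is smooth for $s\in[0,1]$, so $y$ is smooth. It is invariant, and $y(x,0)=x$. Along a solution we have
$$\frac d{ds}\,\phi_{j,v}(X,sb)=\frac1s\,g_v(X,sb)\,\phi_{j,v}(X,sb),$$
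and the coefficient is again smooth. Hence \eqref{eq:triv} holds with $p_v=\phi_{j,v}(\cdot,0)$, and $p_{\gamma v}=p_v$ for $\gamma\in\Gamma$.

Now let $\D'$ be the invariant datum with $S'=0$, with $\phi'_{j,v}=p_v(x_j)$ for focus $j$, and with $\phi'_{j,v}=x_j$ for hyperbolic $j$. Then $M(\D')$ is a direct product, and $\Gamma$ acts on it componentwise. Let $\psi$ replace each focus coordinate $x_j$ by the corresponding invariant function $y$. By Theorem~\ref{thm:smooth}, $\psi$ lifts to an equivariant diffeomorphism $M(\D)\to M(\D')$. So 3 implies 1.
\end{proof}

Call a singularity \emph{simply pinched} if every fiber over a generic point of a focus wall contains exactly one critical orbit. Let $c$ be a chamber of the wall $\Sigma_j$, and let $\Gamma_c\subset\Gamma$ be its stabilizer. The critical orbits in a fiber over a generic point of $c$ correspond to the orbits of $\Gamma_c$ on the vertices of $K_j$. So the condition says that all these actions are transitive, and it depends only on the combinatorial type.

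\begin{corollary}\label{cor:zung}
Every simply pinched singularity, in particular every singularity without focus components, is diffeomorphic to an almost direct product. If $n>2$, then every combinatorial type which is not simply pinched contains a singularity that is not diffeomorphic to any almost direct product.
\end{corollary}
\begin{proof}
The group $\Gamma_c$ fixes $\C\times c$ pointwise. If it is transitive on the vertices of $K_j$, then all $\phi_{j,v}$ coincide over $c$, by invariance of $\D$. If this holds for every $c$, then \eqref{eq:triv} holds with $y=\phi_{j,v}$.

Now suppose that $\Gamma_c$ is not transitive for some $j$ and $c$. Since $n>2$, the wall $\Sigma_j$ has positive dimension. Choose a smooth function $f$ on $\Sigma_j$ which vanishes at the origin and outside $c$, and is positive at generic points of $c$. Fix a vertex $v_0$ of $K_j$, and put
$$\phi_{j,v}=x_j+f_vH_j,\qquad f_v=\sum_{\gamma v_0=v}f\circ\gamma^{-1}.$$
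Put $\phi_{i,v}=x_i$ for $i\neq j$, and $S=0$. This datum is invariant. The action of $\Gamma$ on $L$ does not depend on the datum, so it is still free. Over the origin of $\Sigma_j$ all ideals $(\phi_{j,v})$ coincide. If the family were trivial, they would coincide everywhere. But at a generic point of $c$ we have $f_{v_0}>0$ and $f_v=0$ for $v\notin\Gamma_cv_0$, and $x_j+f_{v_0}\Re x_j$ is not divisible by $x_j$. By Theorem~\ref{thm:zung}, the singularity is not diffeomorphic to an almost direct product.
\end{proof}

\begin{example}\label{ex}
Let $K_1$ be the figure eight, and let $K_2$ be the cycle of length two, with focus index. Let $\Gamma=\Z_2$ exchange the two edges in both graphs, and take $r=k_e=0$ and $\chi=1$. This is the saddle-focus singularity $(\mathcal B\times\mathcal F_2)/\Z_2$ in dimension six, whose fiber contains a single point of rank zero. The two inner faces of the figure eight have trivial stabilizers, so it is not simply pinched. The function $f$ in the proof above is supported on one ray, and is therefore flat. We obtain a singularity whose datum agrees with that of an almost direct product to infinite order at the singular value, but which is not diffeomorphic to any almost direct product.
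\end{example}

\end{document}
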